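\documentclass{article}
\usepackage{a4wide}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\cell}{\mathcal{C}}

\begin{document}
\title{Steady Navier--Stokes films over topography of arbitrary size:\\
Existence, fluid accumulation and capillary oscillations.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the two-dimensional free boundary Navier--Stokes equations for a liquid that flows, under gravity and surface tension, down an uneven substrate. The substrate is a graph that descends on average, with no smallness or periodicity assumption. We prove that steady flows exist for all small values of the flux $q$, and we describe them as $q\to0$. The liquid forms pools, governed by a third order obstacle problem, if and only if the driving force of lubrication theory is negative somewhere. Where this force has a double zero the liquid forms a hump of height $q^{5/17}$, whose shape solves the boundary layer equation of Cuesta and Vel\'azquez. Where a film enters a pool its surface oscillates at least $\log_{10}\log(1/q)-C$ times, with the amplitudes predicted by Wilson and Jones.
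\end{abstract}

\section{Introduction.}
A viscous liquid that runs down an uneven solid forms a thin film in some places and collects in others. Such flows are central to coating technology, and they have been examined at length by numerical and asymptotic methods (see e.g. \cite{KBH}, \cite{MH}, \cite{Poz}). For a steady two-dimensional flow with small flux $q$ over a substrate $y=b(x)$, lubrication theory predicts that the thickness $h$, measured in the $y$ direction, obeys
\begin{equation}\label{filmlaw}
Q\,h^3=3q\,(1+b'^2)^2\,.
\end{equation}
The driving force $Q(x)$ combines gravity with the gradient of the curvature of the substrate. The prediction is meaningless where $Q\le0$, and this is where the liquid is expected to accumulate.

Cuesta and Vel\'azquez \cite{CV1} set out to describe these accumulation regions mathematically. Starting from the Stokes equations, they showed formally that near a double zero of $Q$ the rescaled thickness should solve
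\begin{equation}\label{layer}
\left(\frac{d^3H}{d\xi^3}+\xi^2+a\right)H^3=1\,,\qquad |\xi|^{\frac23}H\to1\quad\mbox{as}\quad|\xi|\to\infty\,.
\end{equation}
In \cite{CV2} they proved that (\ref{layer}) has a solution for each $a\in\R$. Their proof rests on the analysis, in \cite{CV1}, of the growing oscillations of the drainage equation
\begin{equation}\label{drainage}
\left(\frac{d^3\Phi}{d\tau^3}+1\right)\Phi^3=1\,.
\end{equation}
Wilson and Jones \cite{WJ} had found these oscillations formally, and had predicted from them a train of ripples where a falling film enters a pool (see also \cite{BCMOZ}, and \cite{JSS} for experiments on related ripples). The theorems of \cite{CV1} and \cite{CV2} concern ordinary differential equations. They leave open whether the free boundary problem has a steady solution over such a substrate, and whether (\ref{layer}) and (\ref{drainage}) describe it. The case in which $Q$ is negative on an interval of fixed length is not treated there.

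Our goal is to answer these questions for the Navier--Stokes equations, with no restriction on the sign of $Q$. We obtain four results.

First, steady flows exist for all small $q$ over every smooth graph that differs from a descending line by a bounded function with bounded derivatives (Theorem~\ref{th:exist}). The amplitude, the slope and the curvature of the topography may be as large as we please. The free surface has bounded curvature and $cq^{2/5}\le h\le C$; both bounds are sharp.

Second, as $q\to0$ the free surfaces converge, along subsequences, to solutions of a third order obstacle problem. The limit contains pools of liquid if and only if $Q<0$ somewhere. It is unique, for instance, for a localised obstacle of any size (Theorem~\ref{th:pools}).

Third, away from the pools (\ref{filmlaw}) holds where $Q>0$. At a double zero of $Q$ there is a hump of width $q^{1/17}$ and height $q^{5/17}$ whose shape converges to the solution of (\ref{layer}), and that solution is unique (Theorem~\ref{th:layer}). This justifies the boundary layer of \cite{CV1}.

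Fourth, where a film enters a pool the free surface oscillates at least $\log_{10}\log(1/q)-C$ times. Counting upstream from the pool, the thickness at the $j$-th trough and at the $j$-th crest is asymptotic to an explicit multiple of
\begin{equation}\label{exponents}
q^{\frac13(1+2\cdot10^{-j})}\qquad\mbox{and}\qquad q^{\frac13(1-10^{-j})}\,,
\end{equation}
respectively (Theorem~\ref{th:osc}). This is the cascade of \cite{WJ}.

Steady Navier--Stokes flows over a perturbed plane have been constructed for small data in \cite{AB}, \cite{NP}, \cite{PS} and \cite{Soc}. These works perturb a known state that fills a layer of positive thickness. For large viscous surface waves there are two recent results over a flat bottom. Banihashemi and Nguyen \cite{BN} obtain slowly travelling waves near a large static state sustained by an applied stress, and Abraham and Wheeler \cite{AW} obtain a global branch of roll waves. For the viscous shallow water equations over general topography, Stevenson and Tice \cite{ST} construct global curves of steady states, along which the surface may touch the bottom or become unbounded. To our knowledge, there is no earlier existence theorem for Navier--Stokes films over large topography at a fixed inclination, nor a derivation of (\ref{layer}) or (\ref{exponents}) from the equations of fluid motion.

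The difficulty is that there is no state to perturb. The limiting domain is degenerate, and by the fourth result the solution has an unbounded number of length scales. We therefore do not construct an approximate solution. Instead we use the flux of mechanical energy through a cross section to show that the free surface satisfies an \emph{exact} thin-film equation. The flow enters this equation only through a coefficient, which is bounded above and below because it measures the dissipation, and through a small remainder. This information is enough for maximum principles, which give existence, and for blow-up arguments, which give the asymptotics.

Several of the tools are classical. Treating the normal stress condition separately goes back to Pukhnachev \cite{Puk}. Our weighted energy estimate is in the spirit of Ladyzhenskaya and Solonnikov \cite{LS}, and the selection of blow-up points is the doubling argument of \cite{PQS}. The neck profile of Section~\ref{sec:osc} is due to Jones and Wilson \cite{JW} and was studied rigorously in \cite{CV1}. We do not address uniqueness or stability of the flow for fixed $q$. The asymptotic results apply to all solutions that obey the bounds of Theorem~\ref{th:exist}.

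The paper is organised as follows. In Section~\ref{sec:model} we formulate the problem and derive the exact thin-film equation. Existence is proved in Section~\ref{sec:exist}. Section~\ref{sec:acc} deals with the pools, with (\ref{filmlaw}) and with (\ref{layer}), and Section~\ref{sec:osc} with the oscillations. A local estimate for the Stokes system is proved in Appendix~1, and two facts on third order equations in Appendix~2.

\section{Derivation of an exact thin-film equation}\label{sec:model}
\subsection{The free boundary problem}
We use Cartesian coordinates $(x,y)$ in which gravity is $(g_1,-g_2)$, with $g_2>0$. The substrate is $\partial\Omega_s=\{y=b(x)\}$. We fix numbers $m$ and $B$ and assume throughout that
\begin{equation}\label{substrate}
\gamma:=g_1-g_2m>0\,,\qquad \|b-mx\|_{C^6(\R)}\le B\,.
\end{equation}
The first condition says that the substrate descends on average. The number $B$ is arbitrary. Since the $y$ axis need not be vertical, the substrate may have vertical and overhanging parts.

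The free surface is $\partial\Omega_f=\{y=f(x)\}$, with unit tangent $T$ and outer unit normal $N$. The liquid fills $\Omega=\{b<y<f\}$ and $h=f-b>0$. Given the surface tension $\sigma>0$, we define the \emph{head} of a graph, and the driving force, by
\[
\Pi[f]=g_2f-g_1x-\sigma\,(w(f'))'\,,\qquad w(r)=\frac{r}{\sqrt{1+r^2}}\,,\qquad Q=-\frac{d}{dx}\Pi[b]\,.
\]
Up to a positive factor, $Q$ is the function so named in \cite{CV1}. Let $u$ be the velocity, $D(u)$ the symmetric part of $\nabla u$, and $p$ the sum of the pressure and the potential $g_2y-g_1x$. With $\Rey\ge0$ fixed, the steady problem with flux $q>0$ is
\begin{gather}
\Rey\,(u\cdot\nabla)u-\Delta u+\nabla p=0\,,\quad \operatorname{div}u=0\quad\mbox{in }\Omega\,,\label{NS}\\
u=0\ \mbox{ on }\partial\Omega_s\,,\qquad u\cdot N=T\cdot D(u)N=0\ \mbox{ on }\partial\Omega_f\,,\qquad \int_b^fu_1\,dy=q\,,\label{BC}\\
p-2N\cdot D(u)N=\Pi[f]\quad\mbox{on }\partial\Omega_f\,.\label{stress}
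\end{gather}
Solutions are classical: $f\in C^2$, $u\in C^1(\overline\Omega)$, $p\in C(\overline\Omega)$, and $u$, $p$ are smooth in $\Omega$. We call $g_1$, $g_2$, $\sigma$, $\Rey$, $m$ and $B$ the \emph{data}.

\subsection{The flow in a prescribed layer}
We first drop (\ref{stress}) and prescribe $h$. For $M\ge1$, let $\mathcal A_M$ be the set of $h\in C^2(\R)$ such that
\[
0<h\le M\,,\quad |h'|\le M\,,\quad|h''|\le M\,,\quad h(x)^{\frac54}|h''(x)-h''(x')|\le M|x-x'|^{\frac14}\quad\mbox{for all }x,x'\,.
\]
In this section $h\in\mathcal A_M$ and $\inf h>0$. Constants depend on $M$ and the data, but never on $\inf h$ or on a period. Since $h$ is positive on $\R$, Taylor's formula gives
\begin{equation}\label{slope}
h'^2\le2Mh\,.
\end{equation}
Thus the layer has almost parallel sides wherever it is thin.

We introduce the coordinate $t(x)=\int_0^x dx'/h(x')$, for which $d\log h/dt=h'$, and the cells
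\[
\cell_r(x_0)=\{(x,y)\in\Omega:\ |t(x)-t(x_0)|<r\}\,,\qquad \tfrac12\le r\le2\,.
\]
On a cell $h$ is comparable to $h(x_0)$. After a translation and a dilation by $1/h(x_0)$, a cell has width and thickness bounded above and below, and its top and bottom are bounded in $C^{2,1/4}$. The rescaled cells are therefore images of a square under a family of diffeomorphisms that is precompact in $C^1$. Korn's inequality is stable under $C^1$ small changes of the diffeomorphism. Hence, with a uniform constant,
\begin{equation}\label{korn}
\int_{\cell_r}\left(|\nabla v|^2+h^{-2}|v|^2\right)\le C\int_{\cell_r}|D(v)|^2\qquad\mbox{if } v=0\mbox{ on }\partial\Omega_s\,.
\end{equation}

Consider the Stokes system $-\Delta v+\nabla p=F$, $\operatorname{div}v=0$, with the conditions (\ref{BC}) and any $q\in\R$. A weak solution is a field $v=\nabla^\perp\chi=(\chi_y,-\chi_x)$, with $\chi\in H^2_{loc}(\overline\Omega)$, such that $\chi=|\nabla\chi|=0$ on $\partial\Omega_s$, $\chi=q$ on $\partial\Omega_f$, and
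\begin{equation}\label{weak}
\int_\Omega2D(v):D(\nabla^\perp\eta)=\int_\Omega F\cdot\nabla^\perp\eta
\end{equation}
for all $\eta\in H^2$ of bounded support that satisfy these boundary conditions with $q=0$. We write
\[
\|v\|_*=\sup_\Omega\left(h|v|+h^2|\nabla v|\right)\,.
\]

\begin{lemma}[Uniform Stokes estimate]\label{lem:stokes}
Let $v$ be a weak solution with $\sup_{x}\|\nabla v\|_{L^2(\cell_1(x))}<\infty$, and let $\mathcal N=|q|+\sup h^3|F|$. Then $\|v\|_*\le C\mathcal N$, and the $C^{1/4}$ seminorms of $\nabla v$ and $p$ on $\cell_1(x_0)$ are at most $C\mathcal Nh(x_0)^{-9/4}$.
\end{lemma}

\begin{proof}
Write $\chi=\chi_0+\phi$ with $\chi_0=q(y-b)^2/h^2$, so that $|\nabla^2\chi_0|\le C|q|h^{-2}$. Let $t_0=t(x_0)$ and $\vartheta=\exp(-\delta\sqrt{1+(t-t_0)^2})$, where $0<\delta<1$. Then $h|\vartheta'|+h^2|\vartheta''|\le C\delta\vartheta$. Since $\vartheta$ decays exponentially, we may take $\eta=\vartheta^2\phi$ in (\ref{weak}). On each vertical segment,
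\[
\int\left(h^{-4}\phi^2+h^{-2}|\nabla\phi|^2\right)dy\le C\int|\nabla^2\phi|^2dy\,.
\]
We use this for the terms that contain $F$ or derivatives of $\vartheta$. For the main term we use (\ref{korn}) on a partition of $\Omega$ into cells. With $X^2=\int_\Omega\vartheta^2|\nabla^2\phi|^2$ the result is
\[
(c-C\delta)X^2\le C\mathcal NX\left(\int_\Omega\vartheta^2h^{-4}\right)^{\frac12}=C\mathcal NX\left(\int_\R\vartheta^2h^{-2}dt\right)^{\frac12}.
\]
We fix $\delta$ so that $C\delta\le c/2$. By (\ref{slope}), the function $\log\min\{h,\delta^2/(8M)\}$ has Lipschitz constant $\delta/2$ in the variable $t$. As $h\le M$, it follows that $h^{-1}\le Ch(x_0)^{-1}e^{\delta|t-t_0|/2}$. Hence $X\le C\mathcal N/h(x_0)$, and $\|\nabla v\|_{L^2(\cell_2(x_0))}\le C\mathcal N/h(x_0)$. We conclude by applying Lemma~\ref{lem:local} of Appendix~1 in the rescaled cell.
\end{proof}

Only the bounds on the derivatives of $b$ were used, so the lemma also holds in straight strips of any fixed slope. If $b-mx$ and $h$ have period $L$, we call a field periodic when it is invariant under $(x,y)\mapsto(x+L,y+mL)$.

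\begin{lemma}\label{lem:fixed}
There is $M_1$, depending only on $M$ and the data, with the following property. If $b-mx$ and $h$ have period $L$ and $0<q\le1/M_1$, then (\ref{NS})--(\ref{BC}) has exactly one solution, up to a constant in $p$, with $u$ periodic and $\|u\|_*\le M_1q/(1+\sqrt{M_1})$.
\end{lemma}

\begin{proof}
For periodic $F$ the Stokes problem has a unique periodic weak solution, by the Lax--Milgram theorem and Korn's inequality. Let $\mathcal Tv$ be this solution for $F=-\Rey\,(v\cdot\nabla)v$. Lemma~\ref{lem:stokes} gives
\[
\|\mathcal Tv\|_*\le C(q+\|v\|_*^2)\,,\qquad \|\mathcal Tv-\mathcal T\tilde v\|_*\le C(\|v\|_*+\|\tilde v\|_*)\|v-\tilde v\|_*\,.
\]
If $M_1$ is large, the radius in the statement is at least $2Cq$ and at most $M_1^{-1/2}$. So $\mathcal T$ is a contraction of that ball. The fixed point is a classical solution by Lemma~\ref{lem:local} and interior regularity.
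\end{proof}

\subsection{The normal stress}
The next lemma replaces the lubrication approximation. It is valid in thin and in deep parts of the layer alike.

\begin{lemma}\label{lem:reduce}
Let $0<q\le1$ and let $(u,p)$ solve (\ref{NS})--(\ref{BC}) with $\|u\|_*\le M_1q$. Then, on $\partial\Omega_f$,
\[
p-2N\cdot D(u)N=P+E\,,\qquad P'=-\frac{q\rho}{h^3}\,,\qquad \rho(x)=\frac{h(x)^2}{q^2}\int_{\cell_{1/2}(x)}2|D(u)|^2\,,
\]
where, with constants that depend only on $M$, $M_1$ and the data,
\begin{equation}\label{rhoE}
\frac1\Theta\le\rho\le\Theta\,,\qquad|E|\le\frac{Cq}{h^2}\,,\qquad\|E\|_{C^{1/4}(\R)}\le Cq\,(\inf h)^{-\frac94}\,.
\end{equation}
Moreover, $\rho(x)-3(1+b'(x)^2)^2\to0$ as $q+h(x)\to0$, uniformly over all such flows.
\end{lemma}

\begin{proof}
The energy flux $\mathbf j=(p+\frac12\Rey|u|^2)u-2D(u)u$ satisfies $\operatorname{div}\mathbf j=-2|D(u)|^2$. By (\ref{BC}) its normal component vanishes on $\partial\Omega$. Thus $\mathcal E(x)=\int_b^fj_1\,dy$ has derivative $-\int_b^f2|D(u)|^2dy$. Regarding $\mathcal E$ as a function of $t$, we define
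\[
P(x)=\frac1q\int_{t(x)-1/2}^{t(x)+1/2}\mathcal E\,dt\,,
\]
and we let $E$ be the remainder. This gives the formula for $P'$.

The upper bound for $\rho$ follows from $\|u\|_*\le M_1q$. The flux condition gives $q^2\le h\int_b^f|u|^2dy$. Integrating in $t$ we get $q^2\le\int_{\cell_{1/2}}|u|^2$, and (\ref{korn}) yields the lower bound.

Lemma~\ref{lem:stokes} applies with $\mathcal N\le Cq$, so the oscillation of $p$ on $\cell_1(x)$ is at most $Cq/h(x)^2$. Since $\int u_1dy=q$ and $\int|u|\,dy\le Cq$, we have $\mathcal E/q=p(x,f(x))+O(q/h(x)^2)$ on that cell. This proves the bound for $|E|$. The normal stress and $P$ both have $C^{1/4}$ seminorm at most $Cqh(x)^{-9/4}$ on $\cell_1(x)$. Points with $|t(x)-t(x')|\ge1$ satisfy $|x-x'|\ge\inf h$. The last bound in (\ref{rhoE}) follows.

Finally, take a sequence of flows and of points $x$ with $q+h(x)\to0$ and $b'(x)\to r$. We dilate by $1/h(x)$ about $(x,b(x))$ and multiply the velocity by $h(x)/q$. By (\ref{slope}) the domains converge, locally in $C^2$, to a straight strip of slope $r$ and normal thickness $d=(1+r^2)^{-1/2}$. The Reynolds number becomes $q\,\Rey\to0$. By Lemma~\ref{lem:stokes}, a subsequence of the velocities converges locally in $C^1$ to a Stokes flow in the strip, with unit flux and bounded gradient. The parallel flow with speed $3(2dz-z^2)/(2d^3)$ at distance $z$ from the bottom is another such flow. The two coincide, by Lemma~\ref{lem:stokes} with $\mathcal N=0$. The parallel flow dissipates $3/d^3$ per unit length, and the limit cell has length $1/d$. Hence $\rho\to3/d^4=3(1+r^2)^2$.
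\end{proof}

The remaining condition (\ref{stress}) now reads
\begin{equation}\label{exact}
\Pi[b+h]=P+E\,,\qquad P'=-\frac{q\rho}{h^3}\,.
\end{equation}
This is the exact thin-film equation. The functions $\rho$ and $E$ do not change if a constant is added to $p$. In particular they are periodic for periodic flows.

\section{Existence of steady flows}\label{sec:exist}
\begin{theorem}\label{th:exist}
There exist $q_0>0$ and $M\ge1$, depending only on the data, such that for every $b$ satisfying (\ref{substrate}) and every $0<q<q_0$ the problem (\ref{NS})--(\ref{stress}) has a solution with
\begin{equation}\label{bounds}
h\in\mathcal A_M\,,\qquad h\ge q^{\frac25}/M\,,\qquad\|u\|_*\le Mq\,.
\end{equation}
If $b-mx$ is periodic, then $h$ and $u$ can be chosen periodic with the same period.
\end{theorem}

The proof depends on an a priori estimate for (\ref{exact}). Its main feature is that the bounds on the geometry do not depend on $\Theta$. Let $S=1+\max\{|m|+B,|g_1|/g_2\}$. We fix a smooth function $\tilde w$ that equals $w$ on $[-S,S]$ and satisfies $0<c\le\tilde w'\le1$ on $\R$. We denote by $\tilde\Pi$ the head with $\tilde w$ in place of $w$.

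\begin{lemma}[A priori bounds]\label{lem:apriori}
There exist $\varepsilon_0\in(0,1)$ and $M_0\ge1$, depending only on the data, with the following property. Let $b-mx$ and $h\in C^2$ have a common period, with $h>0$, and suppose that
\[
\tilde\Pi[f]=P+E\,,\qquad P'=-q\rho h^{-3}\,,\qquad\Theta^{-1}\le\rho\le\Theta\,,\qquad\|E\|_{C^{1/4}}\le\varepsilon_0\,,
\]
with $\rho$ continuous. If $q>0$ is small, depending on $\Theta$ and the data, then $|f'|<S$, $h\in\mathcal A_{M_0}$ and $h\ge c\,(q/\Theta)^{2/5}$.
\end{lemma}

\begin{proof}
Here $c$ and $C$ depend only on the data. Let $Z=g_2f-g_1x$ and $Y=Z-P$. Then
\begin{equation}\label{Yeq}
\sigma(\tilde w(f'))'=Y-E\,,\qquad Y'=g_2f'-g_1+q\rho h^{-3}\,.
\end{equation}

\emph{Step 1: $f'<S$.} Suppose that $f'$ attains its maximum at $x_0$ and that $f'(x_0)\ge S$. Then $Y(x_0)=E(x_0)$. To the right of $x_0$ we have $Y'\ge g_2/2$ as long as $f'\ge S-\frac12$, and therefore
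\[
\sigma\tilde w(f'(x_0+r))-\sigma\tilde w(f'(x_0))\ge\tfrac14g_2r^2-2\varepsilon_0r\ge-4\varepsilon_0^2/g_2\,.
\]
If $\varepsilon_0$ is small, $f'$ never drops to $S-\frac12$. So the inequality holds for all $r>0$, which is impossible for a periodic function.

\emph{Step 2: $f''\le C$ where $h\le1$.} If $h(x)\le1$, then $Z\ge Z(x)-C$ on $[x,x+1]$, because $f>b$. Since $P$ decreases, $Y\ge Y(x)-C$ there. Suppose that $Y(x)\ge C+1+\sigma k$ with $k>0$. Then $f''\ge k$ on $[x,x+1]$. By Step~1, $f'(x+r)\le S-k(1-r)$ for $0\le r\le1$, and thus
\[
-S\le f(x+1)-f(x)\le S-k/2\,.
\]
Hence $k\le4S$. This bounds $Y(x)$, and so $f''(x)$, from above.

\emph{Step 3: $f'>-S$.} Suppose that $h(x)\le1$ and $h'(x)<0$. Integrating $h'h''$ up to the next zero of $h'$ and using Step~2, we find $h'(x)^2\le Ch(x)$. At points where $f'\le-S+\frac12$ we have $h'\le-\frac12$, and hence $h\ge c$. At such points $Y'\le-g_2/2+q\Theta c^{-3}\le-g_2/4$ if $q$ is small. The argument of Step~1, with the signs reversed, now applies at a minimum of $f'$.

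\emph{Step 4: The curvature.} By Steps 1 and 3 and (\ref{Yeq}), $Y'\ge-C$ and the integrals of $Y$ over unit intervals are bounded. Therefore
\begin{equation}\label{curv}
|Y|+|f''|\le C\,,\qquad\int_x^{x+1}q\rho h^{-3}\le C\,.
\end{equation}

\emph{Step 5: The thickness.} We have $g_2h=(P+\gamma x)+Y-g_2(b-mx)$. Where $h>1$, we have $(P+\gamma x)'\ge\gamma-q\Theta\ge\gamma/2$. Thus, if $h>1$ on $(x,x')$,
\[
g_2\left(h(x')-h(x)\right)\ge\tfrac12\gamma(x'-x)-C\,.
\]
Since $h$ is periodic, every component of $\{h>1\}$ has a finite right end $x'$, at which $h=1$. It follows that $h\le C$. If $h(x)\le1$, then (\ref{curv}) and the argument for (\ref{slope}) give $h\le Ch(x)$ on $[x,x+\sqrt{h(x)}]$. The integral bound in (\ref{curv}) then yields $q\Theta^{-1}h(x)^{-5/2}\le C$, which is the lower bound.

\emph{Step 6: The H\"older bound.} For small $q$, Step~5 gives $q\Theta\le h$, and so $|Y'|\le Ch^{-2}$. Hence $h(x)^{5/4}|Y(x)-Y(x')|\le C|x-x'|^{1/4}$ if $|x-x'|\le ch(x)$. For the other values of $x'$ this follows from (\ref{curv}). As $f''=(Y-E)/(\sigma\tilde w'(f'))$, the same bound holds for $h''$.
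\end{proof}

\begin{proof}[Proof of Theorem \ref{th:exist}]
Assume first that $b-mx$ has period $L$, and let $\mathcal X$ be the space of continuous $L$-periodic functions. The set
\[
\mathcal A=\{h\in\mathcal A_{M_0}\cap\mathcal X:\ h\ge q^{3/7}\}
\]
is compact in $\mathcal X$. For small $q$, Lemmas \ref{lem:fixed} and \ref{lem:reduce} define a map $\mathcal S:\mathcal A\to\mathcal X^2$, $h\mapsto(\rho,E)$. Its values satisfy
\begin{equation}\label{Kbounds}
\Theta^{-1}\le\rho\le\Theta\,,\qquad\|E\|_{C^{1/4}}\le Cq^{1/28}\le\varepsilon_0\,,
\end{equation}
where $\Theta$ and $C$ depend only on the data.

The map $\mathcal S$ is continuous. Indeed, if $h_j\to h$ in $\mathcal A$, the convergence holds in $C^2$. The flows, transported to a fixed strip and with normalised pressure, are bounded in $C^{1,1/4}\times C^{1/4}$ on a period. By the uniqueness in Lemma~\ref{lem:fixed}, each of their limit points in $C^1\times C^0$ is the flow associated with $h$.

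Let $\mathcal K$ be the closed convex hull of $\mathcal S(\mathcal A)$. It is compact and its elements satisfy (\ref{Kbounds}). By Dugundji's theorem \cite{Dug}, a continuous map from a closed subset of a metric space into a convex subset of a normed space has a continuous extension with values in the same convex set. Let $\tilde{\mathcal S}:\mathcal X\to\mathcal K$ be such an extension of $\mathcal S$.

Let $\mathcal M=\{\mu\in\mathcal X:\ \mu\ge0,\ \int_0^L\mu=\gamma L\}$. Given $(\mu,\rho,E)\in\mathcal M\times\mathcal K$, we solve
\[
\tilde\Pi[b+\tilde h]=E-\int_0^x\mu
\]
for periodic $\tilde h$. After adding $\gamma x$ to both sides this equation has periodic coefficients, and it is the Euler--Lagrange equation of a uniformly convex functional on the periodic space $H^1$. It therefore has a unique solution. The solution depends continuously on $(\mu,E)$ and lies in a bounded set of $C^2$. Since $\tilde h$ is Lipschitz, there is exactly one constant $k>-\min\tilde h$ for which $h=\tilde h+k$ satisfies $\int_0^Lq\rho h^{-3}=\gamma L$. This identity and the Lipschitz bound keep $h$ between two positive constants, which may depend on $q$ and $L$. Consequently
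\[
(\mu,\rho,E)\mapsto\left(q\rho h^{-3},\,\tilde{\mathcal S}(h)\right)
\]
is a continuous map of the closed convex set $\mathcal M\times\mathcal K$ into a compact subset of itself. By Schauder's theorem it has a fixed point.

At the fixed point the hypotheses of Lemma~\ref{lem:apriori} hold with $P=g_2k-\int_0^x\mu$. Hence $\tilde\Pi[f]=\Pi[f]$. Since $\frac25<\frac37$, we also have $h\in\mathcal A$ for small $q$. Thus $(\rho,E)=\mathcal S(h)$, and the two sides of (\ref{stress}) differ by a constant, which we absorb in $p$. This gives a solution satisfying (\ref{bounds}). Neither $M$ nor the smallness conditions on $q$ depend on $L$.

For a general substrate, we multiply $b-mx$ by a cut-off function that equals one on $[-j,j]$ and extend the product periodically. The new substrates satisfy (\ref{substrate}) with $CB$ in place of $B$. The corresponding solutions obey (\ref{bounds}) and the estimates of Lemma~\ref{lem:stokes} uniformly in $j$, and their pressures are locally bounded by (\ref{stress}). A subsequence converges locally, in $C^2\times C^1\times C^0$, to the required solution $(h,u,p)$.
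\end{proof}

\section{The accumulation regions in the limit $q\to0$}\label{sec:acc}
From now on we consider any sequence of solutions of (\ref{NS})--(\ref{stress}), with fluxes $q_n\to0$ and substrates $b_n$, that satisfy (\ref{substrate}) and (\ref{bounds}) with fixed constants. After passing to a subsequence,
\[
b_n\to b_0\ \mbox{ in }C^5_{loc}\,,\qquad Q_n\to Q_0\ \mbox{ in }C^2_{loc}\,,\qquad h_n\to h_0\ \mbox{ in }C^1_{loc}\,.
\]
The main case is that of a fixed substrate. We let it vary in order to obtain all values of $a$ in (\ref{layer}). The index $n$ will usually be omitted. By Lemma~\ref{lem:reduce} and (\ref{bounds}), equation (\ref{exact}) holds with
\begin{equation}\label{Esmall}
|E|\le Cq^{\frac15}\,.
\end{equation}

\subsection{Pools}
We call the components of $\{h_0>0\}$ \emph{pools}.

\begin{theorem}\label{th:pools}
The limit $h_0$ solves, in the sense of measures, the obstacle problem
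\begin{equation}\label{obstacle}
h_0\in W^{2,\infty}(\R)\,,\qquad h_0\ge0\,,\qquad\frac{d}{dx}\Pi[b_0+h_0]\le0\,,\qquad h_0\,\frac{d}{dx}\Pi[b_0+h_0]=0\,.
\end{equation}
Moreover:
\begin{enumerate}
\item[(i)] For any solution of (\ref{obstacle}) the pools have uniformly bounded length, and each of them contains points $x_1<x_2$ with $Q_0(x_1)>0>Q_0(x_2)$. The set $\{Q_0<0\}$ lies in the closure of $\{h_0>0\}$. In particular, $h_0\equiv0$ if and only if $Q_0\ge0$ everywhere.
\item[(ii)] If $Q_0\ge0$ on some half-line $[X,\infty)$, then (\ref{obstacle}) has only one solution.
\end{enumerate}
\end{theorem}

Thus the surface of a pool is a hydrostatic capillary curve that is tangent to the substrate at both ends. In case (ii), for a fixed substrate, the whole family converges as $q\to0$.

\medskip
\begin{proof}
The heads $\Pi[b+h]$ are locally bounded and converge weakly to $\Pi[b_0+h_0]$. By (\ref{Esmall}) the decreasing functions $P$ have the same limit. Also $P'\to0$ locally uniformly in the pools. This proves (\ref{obstacle}).

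(i) The function $\Pi[b_0+h_0]+\gamma x$ is bounded on $\R$ and has slope $\gamma$ in a pool, so the lengths are bounded. In a pool $(x_-,x_+)$ let
\[
\omega=\sigma\left(w(b_0'+h_0')-w(b_0')\right)\,,\qquad\pi=\Pi[b_0+h_0]-\Pi[b_0]=g_2h_0-\omega'\,.
\]
Then $\pi'=Q_0$. The function $\omega$ has the sign of $h_0'$ and vanishes at $x_\pm$. As $h_0>0$ in the pool, the one-sided limits of $\omega'$ at $x_\pm$ are non-negative. So $\pi\le0$ at both ends, whereas $\int\pi=g_2\int h_0>0$. Hence $\pi$ must first increase and later decrease, which gives $x_1$ and $x_2$. On an interval where $h_0=0$, (\ref{obstacle}) states that $Q_0\ge0$.

(ii) Given two solutions $h_1$ and $h_2$, put $f_i=b_0+h_i$ and
\[
\phi=h_1-h_2\,,\qquad\omega=\sigma(w(f_1')-w(f_2'))=A\phi'\,,\qquad\pi=\Pi[f_1]-\Pi[f_2]=g_2\phi-\omega'\,.
\]
Here $A$ is Lipschitz and lies between two positive constants. By (i), $\phi=0$ for large $x$. Let $(x_-,x_+)$ be a component of $\{\phi\ne0\}$, of length $d$. By symmetry we may assume that $\phi>0$ on it. It lies in a pool of $h_1$, so $d<\infty$ and $\pi$ is non-decreasing on it. We claim that
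\begin{equation}\label{chain}
\omega(x_+)\ne0\,,\qquad\mbox{and}\qquad|\omega(x_-)|\le(1+Cd)\,|\omega(x_+)|\quad\mbox{if $d$ is small.}
\end{equation}

Suppose that $\omega(x_+)=0$. Then the left limit of $\pi$ at $x_+$ is not positive, for otherwise $\omega>0$, and so $\phi<0$, just to the left of $x_+$. Hence $\omega'\ge g_2\phi>0$ on the whole component. Then $\omega<0$ there and $\phi(x_-)>0$, which is absurd.

For the second claim, note that $\omega-g_2\int_{x_-}^x\phi$ has derivative $-\pi$ and is therefore concave. Its values at the ends are $\omega(x_-)\ge0$ and $-k$, where $k=|\omega(x_+)|+g_2\int_{x_-}^{x_+}\phi$. Thus $\omega(x_-+rd)\ge(1-r)\omega(x_-)-rk$ for $0\le r\le1$. Since $\int_{x_-}^{x_+}\omega/A=0$, we obtain
\[
\omega(x_-)\le\frac{\max A}{\min A}\,k\le(1+Cd)\,k\,,
\]
with the extrema taken over the component. Moreover $\omega\ge-k$ gives $\phi\le Ckd$, and so $k\le|\omega(x_+)|+Ckd^2$. This proves (\ref{chain}).

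If $\phi\not\equiv0$, the first part of (\ref{chain}) shows that each component is followed by an adjacent one of the opposite sign. We obtain a bounded increasing sequence of zeros $x_j$ at which $\omega$ alternates in sign. By continuity $\omega(x_j)\to0$. But the lengths $x_{j+1}-x_j$ are summable, so the second part of (\ref{chain}) keeps $|\omega(x_j)|$ away from zero. Hence $\phi\equiv0$.
\end{proof}

\subsection{Rescaling near a point where the layer is thin}
We write (\ref{exact}) as a system. Let
\[
\omega=\sigma(w(f')-w(b'))\,,\qquad A=\sigma\int_0^1w'(b'+rh')\,dr\,,\qquad\psi=g_2h+\Pi[b]-P\,.
\]
Then
\begin{equation}\label{system}
Ah'=\omega\,,\qquad\omega'=\psi-E\,,\qquad\psi'=\frac{q\rho}{h^3}-Q+g_2h'\,.
\end{equation}
Monotone functions that converge weakly to a continuous function converge locally uniformly. Applying this to $P$, we see that $\psi$ converges locally uniformly in the pools, and that $\psi\to0$ locally uniformly in the interior of $\{h_0=0\}$.

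Fix $x_*$ with $h_0(x_*)=0$. As $x\to x_*$ and $n\to\infty$ we have $h\to0$, $h'\to0$ and, using Lemma~\ref{lem:reduce},
\[
A\to A_*:=\sigma(1+b_0'(x_*)^2)^{-\frac32}\,,\qquad\rho\to\rho_*:=3(1+b_0'(x_*)^2)^2\,.
\]
We set $\hat q=\rho_*A_*^3\,q$. Given centres $x_n\to x_*$, lengths $\lambda\to0$ and numbers $G>0$, we put
\begin{equation}\label{scaling}
x=x_n+\lambda\xi\,,\qquad H=\frac{A_*h}{\lambda^3G}\,,\qquad W=\frac{\omega}{\lambda^2G}\,,\qquad\Psi=\frac{\psi}{\lambda G}\,,\qquad\theta=\frac{\hat q}{\lambda^9G^4}\,.
\end{equation}
Suppose that $\lambda G/q^{1/5}\to\infty$ and that $Q(x_n+\lambda\xi)/G\to\mathcal Q(\xi)$ locally uniformly. Then (\ref{Esmall}) and (\ref{system}) give, locally uniformly in $\xi$,
\begin{equation}\label{scaled}
H'=(1+o(1))W\,,\qquad W'=\Psi+o(1)\,,\qquad\Psi'=(1+o(1))\frac{\theta}{H^3}-\mathcal Q+o(1+|W|)\,.
\end{equation}

\begin{lemma}[Compactness]\label{lem:compact}
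Let $(H,W,\Psi)$, with $H>0$, be a sequence of solutions of (\ref{scaled}) that is locally bounded on an open interval, and let $\theta\to\theta_\infty\in[0,\infty)$. Along a subsequence, $H\to H_\infty$ in $C^1_{loc}$ and
\[
H_\infty'''=\theta_\infty H_\infty^{-3}-\mathcal Q\qquad\mbox{on }\{H_\infty>0\}\,.
\]
Moreover, $\Psi\to H_\infty''$ locally uniformly on $\{H_\infty>0\}$ and in the interior of $\{H_\infty=0\}$. If $\theta_\infty>0$, then $H_\infty$ has no zeros.
\end{lemma}

\begin{proof}
The functions $H$ and $W$ are locally equi-Lipschitz, which gives the convergence and the equation. Locally $\Psi'\ge-C$, so the weak convergence $\Psi\to H_\infty''$ is locally uniform on open sets where $H_\infty''$ is continuous. Finally, $\theta H^{-3}$ is locally bounded in $L^1$. If $\theta_\infty>0$, then $H_\infty^{-3}$ is locally integrable by Fatou's lemma, and a Lipschitz function with this property cannot vanish.
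\end{proof}

\subsection{Films and stagnation points}
Problem (\ref{layer}) has a positive solution by \cite[Theorem 1.1]{CV2}, and at most one by Lemma~\ref{lem:unique} of Appendix~2. We denote it by $H_a$.

\begin{theorem}\label{th:layer}
Suppose that $h_0=0$ in a neighbourhood of $x_*$, as is the case if $Q_0\ge0$ on $\R$.
\begin{enumerate}
\item[(a)] If $Q_0(x_*)>0$, then for every sequence $x_n\to x_*$
\begin{equation}\label{law}
\frac{Q(x_n)\,h(x_n)^3}{\rho_*\,q}\to1\,.
\end{equation}
\item[(b)] Let $Q_0(x_*)=0$ and $\beta:=\frac12Q_0''(x_*)>0$. Let $\bar x_n\to x_*$ be the local minimum point of $Q$, let $\bar\lambda=(\hat q/\beta^4)^{1/17}$, and assume that $Q(\bar x_n)/(\beta\bar\lambda^2)\to a\in\R$. Then
\[
\frac{A_*}{\beta\bar\lambda^5}\,h(\bar x_n+\bar\lambda\xi)\to H_a(\xi)\qquad\mbox{in }C^1_{loc}(\R)\,.
\]
Moreover, (\ref{law}) holds whenever $x_n\to x_*$ and $|x_n-\bar x_n|/\bar\lambda\to\infty$.
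\end{enumerate}
\end{theorem}

In case (b) we have $Q_0'(x_*)=0$, because $Q_0\ge0$ near $x_*$. For a fixed substrate $\bar x_n=x_*$ and $a=0$.

The main point of the proof is to exclude humps that are small, but much higher than expected. We treat both cases together, and define
\[
G(x,\lambda)=Q_0(x_*)\quad\mbox{in case (a)}\,,\qquad G(x,\lambda)=\beta\left((x-\bar x_n)^2+\lambda^2\right)\quad\mbox{in case (b)}\,.
\]
Consider the rescaling (\ref{scaling}) with centre $x$, length $\lambda$ and $G=G(x,\lambda)$. The four numbers $\theta$, $H(0)$, $|W(0)|$ and $|\Psi(0)|$ are continuous and non-increasing in $\lambda$. Let $\lambda_0(x)$ be the length for which $\theta=1$. Let $\Lambda(x)\ge\lambda_0(x)$ be the length for which the largest of the four equals one. In both cases $\lambda_0\le Cq^{1/17}$, and so for $\lambda\ge\lambda_0(x)$
\[
\lambda\,G(x,\lambda)\ge\left(\hat q/\lambda_0^5\right)^{\frac14}\ge c\,q^{\frac3{17}}\,.
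\]
Since $\frac3{17}<\frac15$, the condition on $\lambda G$ required for (\ref{scaled}) is met.

\begin{lemma}\label{lem:doubling}
There is $C$ such that $\Lambda\le C\lambda_0$ on a fixed neighbourhood of $x_*$ for all large $n$.
\end{lemma}

\begin{proof}
On a compact neighbourhood of $x_*$ the functions $h$, $\omega$ and $\psi$ tend to zero uniformly, so there $\Lambda\le\delta_n\to0$. If the lemma fails, then along a subsequence there are points $x_n\to x_*$ with $\Lambda(x_n)/\lambda_0(x_n)\to\infty$. The value $\theta_n$ of $\theta$ for the centre $x_n$ and the length $\Lambda(x_n)$ then tends to zero. Choose $R_n\to\infty$ with $R_n\delta_n\to0$ and $R_n^8\theta_n\to0$.

Starting from $x=x_n$, we move to a point $x'$ with $|x'-x|\le R_n\Lambda(x)$ and $\Lambda(x')>2\Lambda(x)$, and we repeat this while such a point exists. The total displacement is at most $2R_n\delta_n$. The process therefore stays in the neighbourhood and stops, at some point $y_n\to x_*$. With $\lambda=\Lambda(y_n)\ge\Lambda(x_n)$ we have
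\[
|y_n-x_n|\le R_n\lambda\,,\qquad\Lambda(y_n+\lambda\xi)\le2\lambda\quad\mbox{for }|\xi|\le R_n\,.
\]
We rescale with centre $y_n$, length $\lambda$ and $G=G(y_n,\lambda)$. The first inequality gives $G(x_n,\Lambda(x_n))\le CR_n^2G$, and so $\theta\le CR_n^8\theta_n\to0$. The second gives $H+|W|+|\Psi|\le C(1+\xi^2)$ for $|\xi|\le R_n$.

In case (a), $\mathcal Q=1$. In case (b),
\[
Q(x)=Q(\bar x_n)+(\beta+o(1))(x-\bar x_n)^2\quad\mbox{as }x\to x_*,\ n\to\infty\,,\qquad Q(\bar x_n)=O(q^{\frac2{17}})\,.
\]
From $\theta\to0$ and $\beta\lambda^2\le G$ we get $G/q^{2/17}\to\infty$. Thus, along a subsequence, $\mathcal Q=(c_1+c_2\xi)^2$ with $c_1^2+c_2^2=1$.

Lemma~\ref{lem:compact} gives a $C^1$ limit with $0\le H_\infty\le C(1+\xi^2)$ and $H_\infty'''=-\mathcal Q$ on $\{H_\infty>0\}$. On a component of this set $H_\infty$ is a polynomial of degree at least three, so the component is bounded. At its ends $H_\infty=H_\infty'=0$. Integrating over it,
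\[
0=\left[H_\infty H_\infty''-\tfrac12H_\infty'^2\right]=\int H_\infty H_\infty'''=-\int\mathcal QH_\infty<0\,.
\]
So there is no component, and $H_\infty\equiv0$. By Lemma~\ref{lem:compact}, $H(0)$, $W(0)$ and $\Psi(0)$ tend to zero, as does $\theta$. This contradicts the definition of $\Lambda(y_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:layer}]
Let $x_n\to x_*$, with $|x_n-\bar x_n|/\bar\lambda\to\infty$ in case (b). We rescale with centre $x_n$, $\lambda=\lambda_0(x_n)$ and $G=G(x_n,\lambda)$. Then $\theta=1$ and $\mathcal Q=1$. For fixed $\xi$ and $C$, both $\lambda_0(x_n+\lambda\xi)/\lambda$ and $G(x_n+\lambda\xi,C\lambda)/G$ tend to one, locally uniformly in $\xi$. By Lemmas \ref{lem:compact} and \ref{lem:doubling}, every subsequence has a limit $H_\infty>0$ that solves (\ref{drainage}) on $\R$ and is bounded together with its first two derivatives. The equation shows that $\int_\xi^{\xi+1}H_\infty^{-3}$ is bounded, and so $\inf H_\infty>0$. By Lemma~\ref{lem:unique}, $H_\infty\equiv1$. Hence $H(0)\to1$, which is (\ref{law}).

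In case (b) we now rescale with centre $\bar x_n$, $\lambda=\bar\lambda$ and $G=\beta\bar\lambda^2$. Then $\theta=1$ and $\mathcal Q=\xi^2+a$. Since $\lambda_0\le\bar\lambda$ everywhere, Lemma~\ref{lem:doubling} gives local bounds. So every subsequence has a limit $H_\infty>0$ that solves the equation in (\ref{layer}). Given $|\xi_j|\to\infty$, choose $n_j\to\infty$ so fast that $\bar\lambda\xi_j\to0$ and $\xi_j^2(H(\xi_j)^3-H_\infty(\xi_j)^3)\to0$ for $n=n_j$. At the points $\bar x_n+\bar\lambda\xi_j$, (\ref{law}) reads $\xi_j^2H(\xi_j)^3\to1$. Thus $H_\infty$ satisfies the condition at infinity in (\ref{layer}), and $H_\infty=H_a$.
\end{proof}

\begin{remark}\label{rem:examples}
Any shape of $Q$ can be realised. Let $m=0$ and $\chi\in C_c^\infty(\R)$. The condition $Q=g_1(1-\chi)$ reads $\sigma(w(b'))''-g_2b'=-g_1\chi$. For small $g_1$ the implicit function theorem gives an exponentially decaying solution $b'$, and (\ref{substrate}) holds. In particular every $a\in\R$ occurs in Theorem~\ref{th:layer}. The proof above did not use the existence of $H_a$, so it also gives a new proof of the theorem of \cite{CV2}.
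\end{remark}

\section{The entrance to a pool}\label{sec:osc}
In this section $x_*$ is a point where a film enters a pool. This means that, for some $\delta>0$,
\begin{equation}\label{entrance}
h_0=0\ \mbox{ on }[x_*-\delta,x_*]\,,\qquad h_0>0\ \mbox{ on }(x_*,x_*+\delta]\,,\qquad Q_*:=Q_0(x_*)>0\,.
\end{equation}
Suppose, for example, that $\{Q_0\le0\}$ is a bounded interval and that $Q_0<0$ somewhere. By Theorem~\ref{th:pools} there is then exactly one pool. It contains the left end of that interval, and so (\ref{entrance}) holds at its upstream end.

Let $\kappa=A_*h_0''(x_*+)$. In the pool $\psi$ converges to a function $\psi_0$ with $\psi_0(x_*+)=\kappa$ and $\psi_0'=-Q_0+g_2h_0'<0$ near $x_*$. If $\kappa\le0$, the limit of (\ref{system}) would make $h_0$ negative. Hence $\kappa>0$.

We use (\ref{scaling}) with centre $x_*$, $G=Q_*$ and $\theta=1$, and we write $\tau$, $\ell$, $\Phi$ for $\xi$, $\lambda$, $H$. Thus
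\[
\Phi(\tau)=\frac{h(x_*+\ell\tau)}{h_*}\,,\qquad h_*=\left(\frac{\rho_*q}{Q_*}\right)^{\frac13}\,,\qquad\ell=\left(\frac{\hat q}{Q_*^4}\right)^{\frac19}\,,
\]
where $h_*$ is the thickness given by (\ref{filmlaw}). System (\ref{system}) becomes a perturbation of (\ref{drainage}),
\begin{equation}\label{pert}
\Phi'=a_1W\,,\qquad W'=\Psi+e\,,\qquad\Psi'=a_2\Phi^{-3}-a_3\,.
\end{equation}
Here $e\to0$ uniformly, and $a_i\to1$ as $\ell\tau\to0$ and $n\to\infty$. After reducing $\delta$ we have $\frac12\le a_i\le2$ and $|e|\le\frac12$ for $|\tau|\le\delta/\ell$ and large $n$.

\subsection{Oscillations: The formal picture}
We recall the mechanism described in \cite{WJ} and \cite{CV1}, reading it upstream. By Lemma~\ref{lem:neck} of Appendix~2 there is a unique positive function $\varphi$ on $\R$ with
\begin{equation}\label{neck}
\varphi'''=\varphi^{-3}\,,\qquad\varphi'(-\infty)=-1\,,\qquad\varphi''(-\infty)=0\,,\qquad\varphi'(0)=0\,,
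\end{equation}
and $\Gamma:=\varphi''(+\infty)$ is positive and finite. Near a deep trough at $\tau=z$ one expects $\Phi\approx s^{-3}\varphi(s^4(\tau-z))$ with $s$ large. This neck joins the slope $-s$ to the curvature $\Gamma s^5$.

Upstream of the neck $\Phi$ is large and $\Phi'''\approx-1$. There one expects $\Phi\approx s^{3/2}V(s^{-1/2}(\tau-z))$, where
\[
V(\xi)=-\tfrac16\,\xi\,(\xi+\sqrt6)^2\quad\mbox{for }-\sqrt6\le\xi\le0\,,\qquad V(\xi)=0\quad\mbox{for }\xi<-\sqrt6\,.
\]
Note that $V'(0)=-1$, $\max V=4\sqrt6/27$ and $V''(-\sqrt6\,+)=\sqrt{2/3}$. This crest thus starts with curvature $\sqrt{2s/3}$, which the next neck upstream has to supply. The first neck has to supply the curvature $\kappa/(Q_*\ell)$ of the pool. We are led to define
\begin{equation}\label{recurrence}
s_1=\left(\frac{\kappa}{\Gamma Q_*\ell}\right)^{\frac15}\,,\qquad s_{j+1}=\left(\frac{2s_j}{3\Gamma^2}\right)^{\frac1{10}}\,.
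\end{equation}

\subsection{Oscillations: The rigorous result}
\begin{theorem}\label{th:osc}
Assume (\ref{entrance}). There is a constant $C$ such that, for large $n$, the function $\Phi$ has local minima $\tau_j^-$ and local maxima $\tau_j^+$,
\[
\tau_1^->\tau_1^+>\tau_2^->\dots>\tau_J^->\tau_J^+\,,\qquad J\ge\log_{10}\log(1/q)-C\,,
\]
with $\Phi(\tau_j^-)\le\frac12$, $\Phi(\tau_j^+)\ge2$ and $\ell\max_j|\tau_j^\pm|\to0$. For each fixed $j$, as $n\to\infty$,
\begin{gather*}
s_j^3\,\Phi(\tau_j^-+s_j^{-4}\zeta)\to\varphi(\zeta)\ \mbox{ in }C^1_{loc}(\R)\,,\qquad
s_j^{-\frac32}\,\Phi(\tau_j^-+s_j^{\frac12}\xi)\to V(\xi)\ \mbox{ in }C^1_{loc}(-\infty,0)\,,\\
\Phi(\tau_j^-)\sim\varphi(0)\,s_j^{-3}\,,\qquad\Phi(\tau_j^+)\sim\frac{4\sqrt6}{27}\,s_j^{\frac32}\,,\qquad\tau_j^--\tau_{j+1}^-\sim\sqrt{6s_j}\,.
\end{gather*}
\end{theorem}

\begin{remark}
By (\ref{recurrence}), $s_j$ is a constant multiple of $q^{-10^{1-j}/45}$. Since $h=h_*\Phi$, this gives (\ref{exponents}). The first trough has thickness of order $q^{2/5}$, so the lower bound in Theorem~\ref{th:exist} cannot be improved.
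\end{remark}

The results of \cite{CV1} cannot be applied directly. The coefficients of (\ref{pert}) are known only up to $o(1)$, and we have to follow the solution upstream, a direction in which the pattern is unstable. We use instead two pointwise inequalities. The first expresses that there is no pool just upstream of $x_*$, and the second that $\Phi$ is positive.

\begin{lemma}\label{lem:ineq}
For large $n$, $|\tau|\le\delta/(2\ell)$ and $1\le d\le\delta/(2\ell)$,
\begin{align}
\Psi&<1+\frac{2}{|W|\Phi^2}\qquad\mbox{wherever }W<0\,,\label{upper}\\
-\Psi&\le C\left(\frac{\Phi}{d^2}+\frac{|W|}{d}+d\right)\,.\label{lower}
\end{align}
\end{lemma}

\begin{proof}
Suppose that (\ref{upper}) fails at $\tau$. As long as $W\le W(\tau)$ on $[\tau-r,\tau]$ we have $\Phi(\tau-r)\ge\Phi(\tau)+\frac12|W(\tau)|r$. The integral of $a_2\Phi^{-3}$ over this interval is then at most $2/(|W(\tau)|\Phi(\tau)^2)$. Hence $\Psi(\tau-r)\ge1+r/2$ and $W'(\tau-r)\ge(1+r)/2$. So the inequality $W\le W(\tau)$ persists down to $-\delta/\ell$, and $\Phi(-\delta/\ell)\ge c(\delta/\ell)^3$. As $h_*=Q_*\ell^3/A_*$, this contradicts $h(x_*-\delta)\to0$.

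For (\ref{lower}) we may assume that $\Psi(\tau)<0$. From $\Psi'\ge-2$ we get $W(\tau-r)\ge W(\tau)+|\Psi(\tau)|r-r^2-r/2$. Therefore
\[
\Phi(\tau)>\int_{\tau-d}^\tau a_1W\ge-2|W(\tau)|d+\tfrac14|\Psi(\tau)|d^2-Cd^3\,,
\]
which is (\ref{lower}).
\end{proof}

By the \emph{neck variables} with centre $z$ and parameter $s$ we mean
\[
\zeta=s^4(\tau-z)\,,\qquad\hat\Phi=s^3\Phi\,,\qquad\hat W=W/s\,,\qquad\hat\Psi=\Psi/s^5\,.
\]
If $s\to\infty$ and $\ell z\to0$, they satisfy (\ref{scaled}) with $\theta=1$ and $\mathcal Q=0$. Inequality (\ref{upper}) becomes
\begin{equation}\label{upperhat}
\hat\Psi<s^{-5}+\frac{2}{|\hat W|\hat\Phi^2}\qquad\mbox{wherever }\hat W<0\,.
\end{equation}
For a local minimum $z$ of $\Phi$ we define $s(z)$ by $\Phi(z)=\varphi(0)\,s(z)^{-3}$.

\begin{lemma}[A jump of the curvature contains a trough]\label{lem:jump}
Let $k\to\infty$, with $\ell k$ bounded, and let $\ell\tau_n\to0$. Suppose that $k^{-1}\Psi(\tau_n+k\xi)$ converges for all small $\xi\ne0$, and that the limit vanishes for $\xi<0$ and tends to $1$ as $\xi\downarrow0$. Then there are local minima $z=\tau_n+o(k)$ of $\Phi$ with $s(z)\sim(k/\Gamma)^{1/5}$.
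\end{lemma}

\begin{proof}
Let $s=(k/\Gamma)^{1/5}$. If $\varepsilon_n\to0$ slowly enough, the points $t_\pm=\tau_n\pm\varepsilon_nk$ satisfy $\Psi(t_-)=o(k)$ and $\Psi(t_+)=k+o(k)$. The hypothesis and $\Psi'\ge-2$ also give
\begin{equation}\label{pinch}
-o(k)\le\Psi\le k+o(k)\qquad\mbox{on }[t_--1,t_++1]\,.
\end{equation}
Choose $t_0\in(t_-,t_+)$ with $\Psi(t_0)=k/2$. Then $W'\ge k/4$ on $[t_0,t_+]$. If $y$ minimises $\Phi$ on this interval, it follows that
\begin{equation}\label{convex}
\Phi(\tau)\ge\Phi(y)+\tfrac1{16}k(\tau-y)^2\qquad\mbox{on }[t_0,t_+]\,.
\end{equation}
Hence $k/3\le\Psi(t_+)-\Psi(t_0)\le2\int_{t_0}^{t_+}\Phi^{-3}\le C\Phi(y)^{-5/2}k^{-1/2}$, that is, $\Phi(y)\le Cs^{-3}$.

We pass to the neck variables with centre $y$. By (\ref{pinch}), $\hat\Psi$ is bounded for $|\zeta|\le s^4$. Also $\hat\Phi(0)$ is bounded. So is $\hat W(0)$, since otherwise $\hat\Phi$ would vanish in $[-1,1]$. By Lemma~\ref{lem:compact} every subsequence has a limit $\tilde\varphi>0$ with $\tilde\varphi'''=\tilde\varphi^{-3}$ and $0\le\tilde\varphi''\le\Gamma$ on $\R$. This function is convex and $\tilde\varphi^{-3}$ is integrable, so it tends to infinity at both ends. Then (\ref{upperhat}) gives $\tilde\varphi''(-\infty)=0$.

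Let $R>0$. If $y+Rs^{-4}\le t_+$, then (\ref{convex}) gives $\Psi(t_+)-\Psi(y+Rs^{-4})\le CR^{-5}k$. Otherwise this difference is at most $2Rs^{-4}$. Thus $\tilde\varphi''(+\infty)=\Gamma$. By Lemma~\ref{lem:neck}, $\tilde\varphi$ is a translate of $\varphi$. As $\hat W'\to\tilde\varphi''>0$ locally uniformly, the zero $z$ of $W$ closest to $y$ is a local minimum with the required properties.
\end{proof}

\begin{lemma}[A trough is preceded by a crest]\label{lem:crest}
Let $z$ be local minima of $\Phi$ with $\ell z\to0$ and $s=s(z)\to\infty$. Then
\[
s^3\Phi(z+s^{-4}\zeta)\to\varphi(\zeta)\ \mbox{ in }C^1_{loc}(\R)\,,\qquad s^{-\frac32}\Phi(z+s^{\frac12}\xi)\to V(\xi)\ \mbox{ in }C^1_{loc}(-\infty,0)\,.
\]
The second convergence is uniform up to $\xi=0$. Moreover, $s^{-1/2}\Psi(z+s^{1/2}\xi)\to V''(\xi)$ for all $\xi<0$ other than $-\sqrt6$.
\end{lemma}

\begin{proof}
By (\ref{bounds}), $s\le Cq^{-1/45}$. Hence $\ell s^{1/2}\to0$, and $\ell\tau\to0$ at all the points considered below.

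\emph{Step 1: The neck.} In the neck variables $\hat\Phi(0)=\varphi(0)$ and $\hat W(0)=0$. By (\ref{lower}) with $d=1$, we have $\hat\Psi\ge-o(1)$ wherever $\hat\Phi$ and $\hat W$ are bounded. Suppose that $\hat\Psi(0)\to\infty$ along a subsequence. To the left of zero $\hat\Phi\ge\varphi(0)$, and so $\hat\Psi'\le C$, as long as $\hat W\le0$. It follows that $\hat\Psi(-1)\to\infty$ and $\hat W(-1)\to-\infty$, against (\ref{upperhat}). So $\hat\Psi(0)$ is bounded.

By Gronwall's lemma, $\hat\Phi$ converges along subsequences to a solution $\tilde\varphi$ of $\tilde\varphi'''=\tilde\varphi^{-3}$, locally on its maximal interval of existence, and $(\hat W,\hat\Psi)\to(\tilde\varphi',\tilde\varphi'')$. This solution is convex. Hence it stays above $\varphi(0)$ and is defined on $\R$. By (\ref{upperhat}), $\tilde\varphi''(-\infty)=0$. Since $\tilde\varphi$ has the minimum $\varphi(0)$ at zero, Lemma~\ref{lem:neck} gives $\tilde\varphi=\varphi$.

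\emph{Step 2: The intermediate region.} Let $0<\varepsilon<\frac12$. We claim that there are $R>1$ and $\eta\in(0,1)$ such that, for large $n$,
\begin{equation}\label{wedge}
|W+s|\le\varepsilon s\qquad\mbox{on }[z-\eta s^{1/2},t_0]\,,\qquad t_0=z-Rs^{-4}\,.
\end{equation}
For large $R$, Step~1 gives $|W(t_0)+s|\le\varepsilon s/4$ and $\frac12\le\Phi(t_0)/(s(z-t_0))\le2$. We move to the left from $t_0$. As long as the inequality in (\ref{wedge}) holds,
\begin{equation}\label{wedge2}
\tfrac14s(z-\tau)\le\Phi(\tau)\le3s(z-\tau)\,,\qquad-Cs^{\frac12}\le\Psi(\tau)\le1+\frac{C}{s^3(z-\tau)^2}\,.
\end{equation}
The bounds for $\Psi$ come from Lemma~\ref{lem:ineq} with $d=s^{1/2}$, and $C$ is an absolute constant. Integrating them, we get $|W(\tau)-W(t_0)|\le C(\eta+1/R)s$. This is less than $\varepsilon s/4$ if $\eta$ and $1/R$ are small, and (\ref{wedge}) follows by continuity.

\emph{Step 3: The crest.} As functions of $\xi=s^{-1/2}(\tau-z)$, the quantities $s^{-3/2}\Phi$, $s^{-1}W$ and $s^{-1/2}\Psi$ satisfy (\ref{scaled}) with $\theta=s^{-9/2}\to0$ and $\mathcal Q=1$. By Step~2 they are locally bounded on $[-\eta,0)$. Further to the left, $\Psi'\ge-2$ gives in turn a local upper bound for the third, a lower bound for the second and an upper bound for the first. The second is also locally bounded above, for otherwise it would be large on a unit interval to the left and $\Phi$ would change sign. Finally, (\ref{lower}) with $d=s^{1/2}$ bounds the third from below.

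Let $H_\infty\in C^1(-\infty,0)$ be a limit given by Lemma~\ref{lem:compact}. Since $\varepsilon$ is arbitrary, Step~2 shows that $H_\infty(0-)=0$ and $H_\infty'(0-)=-1$. On each component of $\{H_\infty>0\}$ it is a cubic with $H_\infty'''=-1$. By (\ref{upper}), $H_\infty''\le0$ wherever $H_\infty>0$ and $H_\infty'<0$. This excludes a component that extends to $-\infty$. A cubic cannot have two double zeros, so the only component is the one that ends at zero. It has a double zero at its left end $-\xi_0$, and so $H_\infty=-\xi(\xi+\xi_0)^2/6$ on it. The slope at zero gives $\xi_0=\sqrt6$. Hence $H_\infty=V$.

The statement on $\Psi$ follows from Lemma~\ref{lem:compact}. The uniformity near $\xi=0$ follows from (\ref{wedge2}) and Step~1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:osc}]
We have $\psi\to0$ to the left of $x_*$ and $\psi\to\psi_0$ to the right, with $\psi_0(x_*+)=\kappa$. So Lemma~\ref{lem:jump} applies with $\tau_n=0$ and $k=\kappa/(Q_*\ell)$. It gives local minima $\tau_1^-$ with $\ell\tau_1^-\to0$ and $s(\tau_1^-)\sim s_1$.

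Let $z$ and $s$ be as in Lemma~\ref{lem:crest}. By that lemma, Lemma~\ref{lem:jump} applies with $\tau_n=z-\sqrt{6s}$ and $k=\sqrt{2s/3}$. We obtain local minima $z'<z$ for which the three ratios
\begin{equation}\label{ratios}
\frac{z-z'}{\sqrt{6s(z)}}\,,\qquad\frac{s(z')}{(2s(z)/(3\Gamma^2))^{1/10}}\,,\qquad\frac{\max_{[z',z]}\Phi}{s(z)^{3/2}\max V}
\end{equation}
tend to one. This is true along any subsequence and for any choice of the points $z$. Arguing by contradiction, we find $\bar n$, $\bar\delta>0$ and $\bar s$ with the following property. If $n\ge\bar n$, and $z$ is a local minimum with $\ell|z|\le\bar\delta$ and $s(z)\ge\bar s$, then there is a local minimum $z'<z$ for which the ratios (\ref{ratios}) differ from one by at most $\frac14$.

Among such points $z'$ we choose one for which the largest of the three differences is within $1/n$ of its infimum. We increase $\bar s$ so that $s(z)\ge\bar s$ implies $s(z')\le s(z)/2$, $\Phi(z)\le\frac12$ and $\max_{[z',z]}\Phi\ge2$.

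Starting from $\tau_1^-$, we define $\tau_{j+1}^-=(\tau_j^-)'$, and we let $\tau_j^+$ maximise $\Phi$ on $[\tau_{j+1}^-,\tau_j^-]$. The total distance travelled is at most $C\sqrt{s_1}=o(1/\ell)$. So the construction continues up to the first index $J$ with $s(\tau_{J+1}^-)<\bar s$. The second ratio gives $\log s(\tau_{j+1}^-)\ge\frac1{10}\log s(\tau_j^-)-C$, and therefore
\[
\log\bar s\ge10^{-J}\log s_1-C\,.
\]
Since $\log s_1\sim\frac1{45}\log(1/q)$, this is the lower bound for $J$. For fixed $j$, induction shows that $s(\tau_j^-)\sim s_j\to\infty$ and that the ratios (\ref{ratios}) tend to one at $z=\tau_j^-$. The remaining statements follow from Lemma~\ref{lem:crest}.
\end{proof}

\renewcommand{\theequation}{A1.\arabic{equation}}\setcounter{equation}{0}
\section*{Appendix 1. A local estimate for the Stokes system}
The fixed point argument does not allow any loss of regularity between the free surface and the stress. We therefore include the following estimate, in which the boundary is only of class $C^{2,1/4}$.

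\begin{lemma}\label{lem:local}
Let $\cell_1\subset\cell_2$ be concentric rescaled cells, and let $v=\nabla^\perp\chi$ be a weak solution of the Stokes problem in $\cell_2$ with $F\in L^\infty$. Then
\[
\|v\|_{C^{1,1/4}(\cell_1)}+[p]_{C^{1/4}(\cell_1)}\le C\left(\|\nabla v\|_{L^2(\cell_2)}+\|F\|_{L^\infty(\cell_2)}\right)\,,
\]
and the boundary conditions hold pointwise. The constant depends only on $M$ and the data.
\end{lemma}

\begin{proof}
Since $\chi$ and $\nabla\chi$ vanish on the bottom, $\|\nabla v\|_{L^2}$ controls $\|\chi\|_{H^2}$. Away from the top, the result follows from the local $W^{2,4}$ estimates for the Stokes system with Dirichlet conditions (see \cite[Chapter IV]{Gal}). Near the top we only need the $L^r$ and Schauder estimates for the Laplacian \cite{GT}.

Let $K=(w(f'))'$ be the curvature of the rescaled top, which is bounded in $C^{1/4}$. Let $\eta\in H^2$ vanish on the top and be supported near one of its points. Since $\chi$ is constant there, integration by parts (\cite[Theorem 3.1.1.1]{Gri}) gives
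\[
\int2D(\nabla^\perp\chi):D(\nabla^\perp\eta)=\int\Delta\chi\,\Delta\eta+2\int_{\partial\Omega_f}K\,\partial_N\chi\,\partial_N\eta\,.
\]
Thus (\ref{weak}) says that $\varpi=\Delta\chi\in L^2$ is a very weak solution of
\begin{equation}\label{vort}
\Delta\varpi=\partial_xF_2-\partial_yF_1\,,\qquad\varpi=-2K\,\partial_N\chi\quad\mbox{on }\partial\Omega_f\,.
\end{equation}

Take a $C^{2,1/4}$ subdomain whose boundary contains a piece of the top, and write $\varpi=\varpi_1+\varpi_2+\varpi_3$ in it. Here $\varpi_1\in W_0^{1,4}\subset C^{1/2}$ solves the equation in (\ref{vort}), and $\varpi_2$ is the harmonic extension of the boundary value multiplied by a cut-off function. The remainder $\varpi_3\in L^2$ is harmonic and vanishes, in the very weak sense, on a smaller piece of the top. Its product with a cut-off function is a very weak solution of a Dirichlet problem with right-hand side in $H^{-1}$. By uniqueness this product lies in $H^1_0$. So $\varpi_3$ is $C^1$ up to that piece, with an estimate.

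Harmonic extension is bounded from $L^4$ to $L^4$ and from $C^{1/4}$ to $C^{1/4}$. We use the decomposition twice, on shrinking neighbourhoods. First, $\partial_N\chi\in H^{1/2}\subset L^4$ on the top, so $\varpi\in L^4$ and $\chi\in W^{2,4}\subset C^{1,1/2}$. The boundary value in (\ref{vort}) is then in $C^{1/4}$, so $\varpi\in C^{1/4}$ and $\chi\in C^{2,1/4}$. Each step comes with the corresponding estimate. The boundary condition in (\ref{vort}) now holds pointwise, and it is equivalent to $T\cdot D(v)N=0$.

Finally, $\nabla p=\operatorname{div}(\nabla v-\nabla v(X))+F$ for any point $X$. We apply Ne\v cas's inequality $\|p-\bar p\|_{L^2}\le C\|\nabla p\|_{H^{-1}}$, where $\bar p$ is the mean, on uniformly Lipschitz neighbourhoods of $X$ of size $r$. It shows that the root mean square oscillation of $p$ on them is $O(r^{1/4})$. Campanato's characterisation of H\"older spaces gives the bound for $p$.
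\end{proof}

\renewcommand{\theequation}{A2.\arabic{equation}}\setcounter{equation}{0}
\section*{Appendix 2. Uniqueness of the limit profiles}
The first lemma covers (\ref{drainage}), with $r=0$, and (\ref{layer}), with $r=\frac23$. The quadratic expression in its proof is a standard device for third order equations (cf. \cite{BPW}). We write $\langle\xi\rangle=(1+\xi^2)^{1/2}$.

\begin{lemma}\label{lem:unique}
Let $r\ge0$ and let $\mathcal Q$ be continuous. The equation $H'''+\mathcal Q=H^{-3}$ has at most one solution on $\R$ for which $\langle\xi\rangle^rH$ lies between two positive constants.
\end{lemma}

\begin{proof}
The difference $\phi$ of two such solutions is bounded and satisfies $\phi'''=-k(\xi)\phi$, with $k$ comparable to $\langle\xi\rangle^{4r}$. Let $\mathcal F=\frac12\phi'^2-\phi\phi''$. Then
\[
\mathcal F'=k\phi^2\ge0\,,\qquad(\phi^2)''=3\phi'^2-2\mathcal F\,.
\]
If $\mathcal F(\xi_0)<0$, then $\phi^2$ is uniformly convex on $(-\infty,\xi_0)$, and so it is unbounded. Hence $\mathcal F\ge0$.

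Let $d=\langle\xi\rangle^{-4r/3}\le1$ and $I=[\xi,\xi+d]$. On $I$ we have $|\phi'''|\le Cd^{-3}|\phi|$. By interpolation, $\phi^2+d^2\phi'^2+d^4\phi''^2\le Cd^{-1}\int_I\phi^2$ on $I$, and therefore
\[
\mathcal F(\xi)\le Cd^{-3}\int_I\phi^2\le C\left(\mathcal F(\xi+1)-\mathcal F(\xi)\right)\,.
\]
The first inequality shows that $\mathcal F$ grows at most polynomially. The two together show that it grows exponentially unless it vanishes identically. So $\mathcal F\equiv0$ and $\phi\equiv0$.
\end{proof}

The second lemma is essentially contained in \cite[Appendix 2]{CV1}, where it is obtained from a phase plane analysis. We give a short direct proof of the form that we use.

\begin{lemma}\label{lem:neck}
Problem (\ref{neck}) has a unique positive solution $\varphi$ on $\R$, and $0<\varphi''(+\infty)<\infty$. Every positive solution of $\tilde\varphi'''=\tilde\varphi^{-3}$ on $\R$ with $\tilde\varphi''(-\infty)=0$ has the form $s^{-3}\varphi(s^4(\zeta-\zeta_0))$, with $s>0$ and $\zeta_0\in\R$.
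\end{lemma}

\begin{proof}
For large $R$ we look for a solution on $(-\infty,-R]$ with $\varphi(-R)=R$. With $v=\varphi'+1$, the equation and the conditions at $-\infty$ are equivalent to
\[
v(\zeta)=\int_{-\infty}^\zeta\frac{\zeta-r}{\varphi(r)^3}\,dr\,,\qquad\varphi(\zeta)=-\zeta+\int_{-R}^\zeta v\,.
\]
On the set $\sup|v|\le\frac12$ we have $\varphi\ge|\zeta|/2$. There the right-hand side has supremum norm and Lipschitz constant $O(1/R)$, so it has a unique fixed point. Any solution that satisfies the conditions at $-\infty$ can be translated into this set, for all large $R$. Thus the solution is unique up to translation.

We continue it to the right. It is convex and $\varphi'\ge-1$. If it reached zero at $\zeta_1$, we would have $\varphi\le\zeta_1-\zeta$ and $\varphi'''\ge(\zeta_1-\zeta)^{-3}$. This forces $\varphi'\to+\infty$, a contradiction. So the solution is global. As $\varphi''$ is positive and increasing, $\varphi$ grows at least quadratically. Hence $\varphi''(+\infty)=\int_\R\varphi^{-3}$ is finite, and $\varphi$ has exactly one critical point, which we place at zero.

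Finally, let $\tilde\varphi$ be as in the statement. It is convex and $\tilde\varphi^{-3}$ is integrable near $-\infty$, so it grows at least linearly there. Then $\tilde\varphi''=O(\zeta^{-2})$, and $\tilde\varphi'(-\infty)=-s$ is finite and negative. The function $s^3\tilde\varphi(s^{-4}\zeta)$ satisfies the equation and the conditions at $-\infty$ in (\ref{neck}), and so it is a translate of $\varphi$.
\end{proof}

\end{document}
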